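\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\nrd}{nrd}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\covol}{covol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{On the class numbers of the ring class fields of conductor $p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ring class fields of $p$-power conductor over an imaginary quadratic field, whose union contains the anticyclotomic $\Z_p$-extension. We show that the primes dividing at least one of their class numbers form a set of density zero. This is the anticyclotomic analogue of a theorem of Horie. The low layers are treated by bounding heights of elliptic units. The high layers are treated by a descent at a supersingular prime, using an effective substitute for Ratner's theorem.
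\end{abstract}

\maketitle

\section{Introduction}

Consider a $\Z_p$-extension of a number field. Iwasawa's theorem describes the power of $p$ in the class numbers of its layers. Much less is known about the other primes $\ell$, because the unit groups are hard to control. For the cyclotomic $\Z_p$-extension of an abelian field there are two general theorems. Washington \cite{Was} proved that the $\ell$-part of the class number is bounded for each $\ell\neq p$. Horie \cite{H1,H2} proved that it is trivial in every layer for a set of primes $\ell$ of density one.

For non-cyclotomic towers over an imaginary quadratic field $K$, Washington's theorem has partial analogues. Lamplugh \cite{Lam} treated towers ramified at a single split prime, and Kundu and Lei \cite{KL} treated anticyclotomic towers. Both assume that $K$ has class number one and that $p,\ell\ge5$ split in $K$. These results bound the $\ell$-part for a fixed $\ell$, but do not decide whether it is trivial. We know of no anticyclotomic tower for which infinitely many primes had been shown to divide none of the class numbers. Here we prove the analogue of Horie's theorem for all $K$ and $p$.

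Let $\OO$ be the ring of integers of $K$ and let $p$ be a prime. We put $\OO_n=\Z+p^n\OO$. We denote the ring class field of $\OO_n$ by $H_n$ and the class number of $H_n$ by $h_n$.

\begin{thm}\label{main}
For every $\nu\ge1$ there is an effectively computable number $\ell_0=\ell_0(K,p,\nu)$ with the following property. If $\ell>\ell_0$ is a prime and
\begin{equation}\label{hyp}
\ell^{2(p-1)}\not\equiv1\pmod{p^\nu},
\end{equation}
then $\ell\nmid h_n$ for all $n\ge0$.
\end{thm}

\begin{cor}\label{density}
The primes which divide the class number of some number field contained in $\bigcup_nH_n$ form a set of natural density zero. In particular this holds for the layers of the anticyclotomic $\Z_p$-extension of $K$.
\end{cor}

\begin{rem}
For example, if $p=3$ then only finitely many primes $\ell\not\equiv\pm1\pmod9$ divide some $h_n$. There is no condition on the class number of $K$ or on the splitting of $p$ and $\ell$. We do not compute $\ell_0$ numerically.
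\end{rem}

The proof begins as Horie's does; see also \cite{MO} for the use of heights in this problem. The quotient $h_n/h_{n-1}$ is essentially the index of a lattice of elliptic units. If $\ell$ divides it, then a product of boundedly many conjugates of an elliptic unit is an $\ell$-th power. The geometry of numbers turns this into a unit of small height. Cyclotomic units have bounded height, and this is what gives the conclusion for abelian fields. For our elliptic units the height bound is $O(n)$, and we obtain only $n\gg\ell^{1/d}$ for a constant $d$.

The main task is therefore to bound $n$ from above. Following the method of Vatsal \cite{Vat} and Cornut \cite{Cor} for Heegner points, we reduce modulo an inert prime $q$. This gives a linear relation among functions on compact quotients of $\SL_2(\Q_p)$, valid along a long unipotent orbit. At this point they apply Ratner's theorem, which gives no bound in terms of $q$. Our $q$ grows with $\ell$, so we need such a bound. We prove directly that the relation forces $n\ll\log q$. We can arrange that $\log q\ll\log\ell$, and the two estimates for $n$ then bound $\ell$.

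Section \ref{sec:pre} recalls elliptic units and the index formula. Section \ref{sec:upper} bounds the height of our unit from above, and Section \ref{sec:lower} bounds the heights of all units of infinite order from below. Section \ref{sec:index} combines these to give $n\gg\ell^{1/d}$. In Section \ref{sec:descent} we carry out the descent and prove Theorem \ref{main} and Corollary \ref{density}. The proposition on unipotent orbits which is used there is proved in Section \ref{sec:unip}.

\section{Preliminaries}\label{sec:pre}

We fix $K\subset\C$, $p$ and $\nu$. All constants, including implied ones, are effective and depend only on these data unless we say otherwise. The letter $\ell$ denotes a prime which satisfies \eqref{hyp} and exceeds a sufficiently large constant. The letter $r$ denotes a prime, and a subscript $r$ means completion at $r$. We write $\OO=\Z+\Z\omega$.

Let $\hat K^\times$ be the group of finite ideles. By class field theory,
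\[
G_n:=\Gal(H_n/K)=\hat K^\times/K^\times\hat\OO_n^\times,\qquad
G_\infty:=\varprojlim G_n=\hat K^\times\Big/K^\times\Z_p^\times\prod_{r\ne p}\OO_r^\times .
\]
The ideles of $\Q$ are trivial in $G_\infty$. We have $G_\infty\simeq T\times\Z_p$ with $T$ finite. We put
\[
e=|T|,\qquad f=2(p-1)\varphi(e),\qquad s=\nu+2+v_p(e\varphi(e)),\qquad d=ep^s .
\]
Then $p^s$ kills the $p$-part of $T$, and $\ell^f\equiv1\pmod e$. By \eqref{hyp}, the closed subgroup of $\Z_p^\times$ generated by $\ell^f$ contains $1+p^s\Z_p$.

For $n\ge2$ the kernel of $G_\infty\to G_n$ is the image of $1+p^n\OO_p$. It is the $p^{n-2}$-th power of the kernel for $n=2$, which is isomorphic to $\Z_p$. Hence there is a constant $n_1\ge 2s$ such that for $n>n_1$ we have $G_n=T\times C_n$, where $C_n$ is a cyclic $p$-group whose subgroup of order $p^s$ consists of the classes of
\[
z_j=1+p^{n-s}j\omega\in\OO_p^\times\qquad(j\in\Z/p^s\Z).
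\]
The map $j\mapsto z_j$ is a homomorphism to $G_n$. From now on $n>n_1$. We put $A=T\times\{z_j\}$, so that $|A|=d$. The element $z=z_{p^{s-1}}$ generates $Z=\Gal(H_n/H_{n-1})$. The extension $H_n/H_{n-1}$ has degree $p$ and is totally ramified at every prime above $p$.

For a lattice $\Lambda\subset\C$ let $\Delta(\Lambda)$ be its discriminant. The number
\[
\Phi(\Lambda)=\log\bigl(|\Delta(\Lambda)|\covol(\Lambda)^6\bigr)
\]
depends only on the homothety class of $\Lambda$. We use three classical facts (\cite{Lang}, \cite{Sch}).

First, $\theta=\Delta(\OO_n)/\Delta(\OO_{n-1})$ lies in $H_n$ and is a unit outside $p$. With a suitable sign in the reciprocity map, its conjugates are $\theta^x=\Delta(x\OO_n)/\Delta(x\OO_{n-1})$. Since $z$ fixes every prime above $p$, the element $\eta=\theta^{1-z}$ is a unit, and
\begin{equation}\label{logeta}
\log|\eta^x|=\Phi(x\OO_n)-\Phi(xz\OO_n).
\end{equation}

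Second, if $\chi$ is a character of $G_n$ with $\chi(z)\neq1$, then Kronecker's limit formula gives
\begin{equation}\label{kron}
0\neq L'(0,\chi)=-\frac1{12}\sum_{x\in G_n}\chi(x)\Phi(x\OO_n).
\end{equation}

Third, if $\Lambda'$ runs over the sublattices of $\Lambda$ of prime index $r$, then
\begin{equation}\label{dist}
\prod_{\Lambda'}\Delta(\Lambda')=\pm r^{-12r}\Delta(\Lambda)^{r+1}.
\end{equation}

We put $\mathcal A=\Z_{(\ell)}[G_n]$ and $U=\OO_{H_n}^\times\otimes\Z_{(\ell)}$, and we let $\pi=1-p^{-1}\sum_{x\in Z}x$. Since $\ell$ is odd and unramified in $H_n$, the group $U$ has no torsion. Note that $\eta^\pi=\eta$.

\begin{lem}\label{index}
The map $\alpha\mapsto\eta^\alpha$ is injective on $\pi\mathcal A$, and the index of its image in $U^\pi$ is the $\ell$-part of $h_n/h_{n-1}$.
\end{lem}

\begin{proof}
We write $\doteq$ for equality up to a factor in $\Z_{(\ell)}^\times$. Let $R_n$ be the regulator of $H_n$. The class number formula gives
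\[
\frac{h_nR_n}{h_{n-1}R_{n-1}}\doteq\prod_{\chi(z)\ne1}|L'(0,\chi)| .
\]
Embed $U$ in $\mathbb R[G_n]$ by $\varepsilon\mapsto\sum_x\log|\varepsilon^x|^2x^{-1}$. Then $R_n$ is, up to $\doteq$, the covolume of $U$ relative to the augmentation ideal of $\mathcal A$. The idempotent $\pi$ splits both lattices, and the parts fixed by $Z$ are the corresponding lattices for $H_{n-1}$. So $R_n/R_{n-1}$ is, up to $\doteq$, the covolume of $U^\pi$ relative to $\pi\mathcal A$.

By \eqref{logeta} and \eqref{kron}, the covolume of $\eta^{\pi\mathcal A}$ relative to $\pi\mathcal A$ is
\[
\prod_{\chi(z)\ne1}24\,|1-\chi(z)|\,|L'(0,\chi)|\neq0 .
\]
The product of the factors $|1-\chi(z)|$ is a power of $p$. Dividing the two covolumes proves the lemma.
\end{proof}

\section{Bounding the height of $\eta$}\label{sec:upper}

We denote the absolute logarithmic Weil height by $\hgt$.

\begin{prop}\label{upper}
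We have $\hgt(\eta)\ll n$.
\end{prop}

\begin{proof}
Since $|G_n|\gg p^n$, by \eqref{logeta} it is enough to show that $\sum_x|\Phi(x\OO_n)|\ll np^n$. Fix representatives $\fa$ of the ideal classes of $\OO$. Each $x\OO_n$ is homothetic to a sublattice $\Lambda$ of one of them, with $\fa/\Lambda$ cyclic of order $p^n$. Let $v$ be a shortest non-zero vector of $\Lambda$. Then $|v|^2\ll p^n$. The Fourier expansion of $\Delta$ on the standard fundamental domain gives
\[
|\Phi(\Lambda)|\ll\covol(\Lambda)/|v|^2\ll p^n/|v|^2 .
\]
A vector $v=p^jv_0$ with $v_0\in\fa\setminus p\fa$ lies in at most $2p^j$ of these sublattices. Hence the sum is
\[
\ll p^n\sum_{\fa}\sum_{j\ge0}p^{-j}\sum_{\substack{v_0\in\fa\\0<|v_0|^2\ll p^n}}|v_0|^{-2}\ll np^n. \qedhere
\]
\end{proof}

\section{A lower bound uniform in the tower}\label{sec:lower}

The following is a simple case of a theorem of Bombieri and Zannier \cite{BZ}.

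\begin{prop}\label{lower}
If $\varepsilon$ is a unit of $H_n$ of infinite order, then $\hgt(\varepsilon)\gg1$.
\end{prop}

\begin{proof}
Fix an odd prime $r\neq p$ which is inert in $K$. It splits completely in $H_n/K$. So $\varepsilon^{r^2-1}-1$ is a non-zero multiple of $r$. Taking the norm to $\Q$, we get $\log r\le\log2+(r^2-1)\hgt(\varepsilon)$.
\end{proof}

\section{Estimate of the unit index}\label{sec:index}

The next lemma is the analogue for $\eta$ of Horie's lemma on cyclotomic units. Its point is that the group $A$ has bounded order.

\begin{lem}\label{horie}
Assume that $\ell\mid h_n/h_{n-1}$. Then there is $\alpha\in\Z[A]$ such that $\eta^\alpha$ is the $\ell$-th power of a unit of $H_n$ and $(1-z)\alpha\not\equiv0\pmod\ell$.
\end{lem}

\begin{proof}
By Lemma \ref{index}, the map $\pi\F_\ell[G_n]\to U^\pi/(U^{\pi})^\ell$ defined by $\eta$ is not injective. Its kernel is an ideal of the semisimple ring $\F_\ell[G_n]$. So it contains a primitive idempotent
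\[
\iota=\frac1{|G_n|}\sum_{x\in G_n}\sum_{\psi\in X}\psi(x)^{-1}x,
\]
where $X$ is the Frobenius orbit of a character $\chi:G_n\to\overline{\F}_\ell^{\,\times}$ with $\chi(z)\ne1$.

Let $\chi_p$ be the component of $\chi$ of $p$-power order, and put $\xi=\chi_p^{p^s}$. By the choice of $f$ and $s$, the characters $\chi^{\ell^{fk}}$ include all the $\chi\xi^k$. Hence $\xi X=X$, and the coefficient of $x$ in $\iota$ vanishes unless $\xi(x)=1$. The character $\xi$ is trivial on $T$, and $\chi_p$ is faithful on $C_n$. So $\ker\xi=A$. Any lift $\alpha\in\Z[A]$ of $\iota$ has the required properties.
\end{proof}

\begin{prop}\label{nlarge}
If $\ell\mid h_n/h_{n-1}$, then $n\gg\ell^{1/d}$.
\end{prop}

\begin{proof}
Take $\alpha$ as in Lemma \ref{horie}. By Dirichlet's theorem on simultaneous approximation, there are an integer $1\le k<\ell$ and $\alpha'\in\Z[A]$ such that $\alpha'\equiv k\alpha\pmod\ell$ and all coefficients of $\alpha'$ are $O(\ell^{1-1/d})$. Then $\eta^{\alpha'}=\varepsilon^\ell$ for a unit $\varepsilon$. Since $(1-z)\alpha'\ne0$, Lemma \ref{index} shows that $\varepsilon$ has infinite order. Propositions \ref{upper} and \ref{lower} give
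\[
1\ll\hgt(\varepsilon)\ll\ell^{-1/d}\hgt(\eta)\ll\ell^{-1/d}n. \qedhere
\]
\end{proof}

\section{Descent at an inert prime}\label{sec:descent}

In this section we prove the complementary bound.

\begin{prop}\label{nsmall}
If $\ell\mid h_n/h_{n-1}$, then $n\ll\log\ell$.
\end{prop}

By Linnik's theorem there is a prime $q\equiv1\pmod\ell$ which is inert in $K$ and satisfies $\log q\ll\log\ell$. Fix a prime $\mathfrak Q$ of $\overline\Q$ above $q$. Since $q$ splits completely in $H_n/K$, the residue field of $H_n$ at $\mathfrak Q$ is $\F_{q^2}$. Fix a surjective homomorphism $\lambda:\F_{q^2}^\times\to\F_\ell$. We have $\lambda(x^{q+1})=2\lambda(x)$, so $\lambda$ is non-trivial on $\F_q^\times$.

\subsection{A function on supersingular curves}

We refer to \cite{Voi} for the standard facts on quaternion algebras used below. The reduction $\mathcal E$ of $\C/\OO$ at $\mathfrak Q$ is supersingular. Its endomorphism ring $R\supset\OO$ is a maximal order in the quaternion algebra $B$ ramified exactly at $q$ and $\infty$. For $r\ne q$ the action on the Tate module identifies $R_r$ with $\operatorname{End}_{\Z_r}(\OO_r)$.

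Let $\mathcal L$ be the set of lattices $\Lambda\subset K$ with $\Lambda_q=\OO_q$. Let $\mathcal S$ be the restricted product of the groups $\SL(K_r)\simeq\SL_2(\Q_r)$ for $r\neq q$. Both $\mathcal S$ and the group $B^\times_{(q)}$ of elements with reduced norm prime to $q$ act on $\mathcal L$, through the completions of a lattice. Let $B^1$ be the group of elements of reduced norm one. By strong approximation, $B^1\SL(K_r)$ is dense in $\mathcal S$ for each $r\ne q$.

For $\Lambda\in\mathcal L$, the quasi-isogeny $\C/\OO\to\C/\Lambda$ has degree prime to $q$ and reduces to a quasi-isogeny $\mathcal E\to\mathcal E_\Lambda$. The number $\Delta(\Lambda)/\Delta(\OO)$ is therefore a $\mathfrak Q$-unit. Its reduction $\delta(\Lambda)$ is the ratio of the discriminants of $\mathcal E_\Lambda$ and $\mathcal E$, taken with respect to corresponding differentials. The curve $\mathcal E$ has a model over $\F_{q^2}$ with Frobenius $-q$, over which all these quasi-isogenies are defined. So $\delta(\Lambda)\in\F_{q^2}^\times$. We put
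\[
F(\Lambda)=\lambda(\delta(\Lambda))+6\lambda([\OO:\Lambda]),
\]
where $[\OO:\Lambda]\in\Q^\times$ is the generalized index. This is essentially a higher Eisenstein element in the sense of \cite{Lec}. Its connection with elliptic units appears in \cite{DHRV}.

\begin{lem}\label{F}
\begin{enumerate}
\item $F(b\Lambda)=F(\Lambda)$ for $b\in B^\times_{(q)}$.
\item For every $\Lambda\in\mathcal L$, the function $g\mapsto F(g\Lambda)$ on $\SL(K_p)$ is not constant.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $b$ act on the tangent space of $\mathcal E$ by $b'\in\F_{q^2}^\times$. The quasi-isogeny attached to $b\Lambda$ is the composite of $b^{-1}$ with the one attached to $\Lambda$. So $\delta(b\Lambda)=(b')^{-12}\delta(\Lambda)$. Moreover $[\OO:b\Lambda]=\nrd(b)[\OO:\Lambda]$, and $\nrd b\equiv(b')^{q+1}\pmod q$. The two changes in $F$ cancel.

(2) Every positive rational number is a reduced norm, so $\mathcal L=B^\times_{(q)}\mathcal S\Lambda$. By (1) and strong approximation, the function takes every value of $F$. It remains to see that $F$ is not constant. Choose a prime $r\neq q$ with $r\not\equiv1\pmod\ell$ and $\lambda(r)\ne0$. By \eqref{dist},
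\[
\sum_{[\Lambda:\Lambda']=r}F(\Lambda')-(r+1)F(\Lambda)=-6(r-1)\lambda(r)\neq0 . \qedhere
\]
\end{proof}

\subsection{The linear relation}

Let $T_1\subset T$ consist of the classes which have a representative with $p$-component $1$. The ideal of such a representative has a power which is generated by a rational number. Hence $T_1$ is in bijection with the square-free products $\fd$ of ramified primes not above $p$. Fix ideles $x_i$ $(i\in\mathcal I)$ representing $T/T_1$, independently of $\ell$. Let $\tau_i\in K_p^\times$ be the $p$-component of $x_i$. We may assume that the other components define an integral ideal $\fa_i$. From the description of $G_\infty$ we have
\begin{equation}\label{tau}
(\tau_i/\tau_j)^e\in K^\times\Q_p^\times,\qquad \tau_i/\tau_j\notin K^\times\Q_p^\times\quad(i\ne j).
\end{equation}

Choose $s'\in\{s,s+1\}$ so that $n-s'=2N$ is even. Use the basis $(p^{s'}\omega,1)$ of $K_p$ to identify $K_p$ with $\Q_p^2$ and $B_p$ with $M_2(\Q_p)$. We put
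\[
S=\SL_2(\Q_p),\qquad u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a=\begin{pmatrix}p&0\\0&p^{-1}\end{pmatrix}.
\]
Thus $au(t)a^{-1}=u(p^2t)$. Let $W_0=\SL_2(\Z_p)$, and let $W_m$ be its principal congruence subgroup of level $p^m$.

Fix an integer $N_\Gamma\ge3$ which is prime to $p$ and divisible by the norms of all the $\fa_i\fd$. We put
\[
\Gamma=\{\gamma\in R[1/p]:\ \nrd\gamma=1,\ \gamma\equiv1\bmod N_\Gamma\},\qquad\Gamma_i=\tau_i^{-1}\Gamma\tau_i .
\]
The $\Gamma_i$ are torsion-free cocompact lattices in $S$.

Now assume that $\ell\mid h_n/h_{n-1}$. Take $\alpha$ as in Lemma \ref{horie}, and write
\[
\beta=(1-z)\alpha=\sum_{i,\fd,j}\beta_{i,\fd,j}\,x_i\fd z_j .
\]
The coefficients are not all divisible by $\ell$. For fixed $i$ and $\fd$ they satisfy
\begin{equation}\label{coset}
\sum_{j\equiv j_0\ (\mathrm{mod}\ p^{s-1})}\beta_{i,\fd,j}=0\qquad\text{for all }j_0.
\end{equation}
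Let $\Lambda_{i,\fd,j}\in\mathcal L$ be the lattice which equals $\fa_i\fd$ outside $p$ and $\tau_iu(j/p^s)\Z_p^2$ at $p$. We define
\[
\Psi_i(g)=\sum_{\fd,j}\beta_{i,\fd,j}F(\tau_ig\tau_i^{-1}\Lambda_{i,\fd,j})\qquad(g\in S).
\]
By Lemma \ref{F}(1), $\Psi_i$ is a function on $\Gamma_i\backslash S/W_{2s}$.

\begin{lem}\label{relation}
We have $\sum_{i\in\mathcal I}\Psi_i(u(t)a^N)=0$ for all $t\in\Z_p$.
\end{lem}

\begin{proof}
By Lemma \ref{F}(1), $F(y\OO_n)$ is a well-defined function of $y\in G_n$, and
\[
\lambda(\theta^y\bmod\mathfrak Q)=F(y\OO_n)-F(y\OO_{n-1})-6\lambda(p).
\]
The element $\theta^{y\beta}=\eta^{y\alpha}$ is the $\ell$-th power of a unit. The last two terms are unchanged under $y\mapsto yz$, so they cancel by \eqref{coset}. We obtain
\[
\sum_{i,\fd,j}\beta_{i,\fd,j}F(yx_i\fd z_j\OO_n)=0 .
\]
Take $y=1+p^{s'}t\omega\in\OO_p^\times$. The completion of $yz_j\OO_n$ at $p$ is
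\[
\Z_p\bigl(1+(p^{s'}t+p^{n-s}j)\omega\bigr)+\Z_pp^n\omega=p^Nu(t)a^Nu(j/p^s)\Z_p^2 .
\]
The scalar $p^N$ does not affect $F$, and the lemma follows.
\end{proof}

\begin{lem}\label{nonconst}
At least one $\Psi_i$ is not constant.
\end{lem}

\begin{proof}
Choose $i$ and $\fd_0$ such that some $\beta_{i,\fd_0,j}$ is prime to $\ell$, and suppose that $\Psi_i$ is constant. By strong approximation, $\sum_{\fd,j}\beta_{i,\fd,j}F(g\Lambda_{i,\fd,j})$ is constant for $g\in\mathcal S$.

We first separate the ideals $\fd$, as in the usual proof of Ihara's lemma. Let $r\ne p$ be ramified in $K$. Split the sum into two parts, according to whether the prime above $r$ divides $\fd$. The parts are right invariant under the stabilizers in $\SL(K_r)$ of two adjacent lattices. Their sum is constant, so each part is invariant under both stabilizers. These generate $\SL(K_r)$, so each part is constant by strong approximation. Repeating this for every such $r$, we see that the part with $\fd=\fd_0$ is constant.

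Write $\beta_j=\beta_{i,\fd_0,j}$. For a vertex $v$ of the Bruhat--Tits tree of $S$, let $\phi(v)$ be the value of $F$ at a lattice which equals $\fa_i\fd_0$ outside $p$ and represents $\tau_iv$ at $p$. Let $v_j$ be the vertex $u(j/p^s)\Z_p^2$. Then $\sum_j\beta_j\phi(gv_j)$ is independent of $g\in S$. Translating $j$, we may assume that $\ell\nmid\beta_0$.

For $j\neq0$ the vertex $v_j$ has distance $2(s-v_p(j))$ from $v_0$, and lies in the direction of the neighbour $v^-=\Z_p\oplus p\Z_p$. The lower unipotent matrices in $W_1$ form a pro-$p$ group which fixes $v_0$. This group is transitive on the vertices at any given distance from $v_0$ in the direction of $v^-$. We average over it on the right of $g$, which is possible because $\ell\neq p$.

By \eqref{coset}, the total coefficient is $\beta_0$ at distance $0$, is $-\beta_0$ at distance $2$, and is $0$ at all greater distances. It follows that
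\[
(p+1)\phi(gv_0)-\sum_{w\text{ adjacent to }gv^-}\phi(w)
\]
is independent of $g$. The stabilizer of $v^-$ is transitive on its neighbours, and $\ell\nmid p+1$. So $\phi$ takes the same value at all neighbours of $gv^-$, for every $g$. Hence $\phi$ is constant on $Sv_0$. This contradicts Lemma \ref{F}(2).
\end{proof}

The proof of the next proposition is postponed to Section \ref{sec:unip}.

\begin{prop}\label{key}
There is a constant $C$ with the following property. Let $\Psi_i:\Gamma_i\backslash S/W_{2s}\to\F_\ell$ $(i\in\mathcal I)$ be any functions, and let $N\ge C\log q$. If $\sum_i\Psi_i(u(t)a^N)=0$ for all $t\in\Z_p$, then every $\Psi_i$ is constant.
\end{prop}

\begin{proof}[Proof of Proposition \ref{nsmall}]
Lemmas \ref{relation} and \ref{nonconst} and Proposition \ref{key} give $N<C\log q$. Since $n\le2N+s+1$ and $\log q\ll\log\ell$, we have $n\ll\log\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
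We take $\ell_0$ larger than $h_0,\dots,h_{n_1}$. Suppose that $\ell$ divides some $h_n$, and take the least such $n$. Then $n>n_1$ and $\ell\mid h_n/h_{n-1}$. Propositions \ref{nlarge} and \ref{nsmall} give $\ell^{1/d}\ll n\ll\log\ell$. This bounds $\ell$ effectively.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
A prime not dividing $2pe$ does not divide $[H_n:\Q]$. If such a prime divides the class number of a subfield of $H_n$, then it divides $h_n$. By Theorem \ref{main}, all but finitely many of the primes in question therefore violate \eqref{hyp}. They lie in at most $4(p-1)$ classes modulo $p^\nu$, so their upper density is at most $4(p-1)/\varphi(p^\nu)$. Now let $\nu\to\infty$.
\end{proof}

\section{Relations along unipotent orbits}\label{sec:unip}

It remains to prove Proposition \ref{key}. We remove the terms of a relation one at a time by comparing it at two nearby points of the orbit. The comparison is the drift argument from Ratner's work on joinings \cite{Rat}. Lemma \ref{avoid} is a form of the linearization method of Dani and Margulis \cite{DM}. Lemma \ref{closing} is a closing lemma of the kind used in \cite{EMV} and \cite{LM}. We give full proofs, because we need the dependence on $q$.

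Here $|\cdot|$ is the $p$-adic absolute value, $\|\cdot\|$ is the maximum norm on $M_2(\Q_p)$, and $\Z_p$ has measure $1$. For $Y\in M_2(\Q_p)$ we put $Y^0=2Y-\tr Y$. For $b\in B$ and $g\in S$ we put
\[
b_{ij}(g)=(\tau_ig)^{-1}b\,(\tau_jg).
\]
The trace of this matrix does not depend on $g$.

\begin{lem}\label{facts}
The following hold uniformly in $g\in S$ and $i,j\in\mathcal I$.
\begin{enumerate}
\item If $0\ne b\in R[1/p]$, then $\nrd b\gg\|b_{ij}(g)\|^{-2}$.
\item There is $y\in R[1/p]$ with $\nrd y\ll q^2$, $\|y_{ij}(g)\|\le1$ and $|\tr y_{ij}(g)|=1$.
\item $W_0$ acts freely on $\Gamma_i\backslash S$, and $\#(\Gamma_i\backslash S/W_l)\ll qp^{3l}$.
\item For each $m$ there is $C(m)$ such that $\Gamma_igW_ma^NW_m=S$ for $N\ge C(m)\log q$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\nrd b$ is a positive element of $\Z[1/p]$, we have $\nrd b\ge|\nrd b|^{-1}$. Moreover $|\nrd b|\ll|\det b_{ij}(g)|$.

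(2) The $y\in R[1/p]$ with $\|y_{ij}(g)\|\le1$ form a lattice of covolume $O(q)$ for the Euclidean norm $\sqrt{\nrd}$. Its minimum is $\gg1$ by (1). By Minkowski's second theorem it has a basis of vectors of length $O(q)$. This basis spans $M_2(\Z_p)$ over $\Z_p$, so one of its members has unit trace.

(3) This follows from the torsion-freeness of $\Gamma$ and Eichler's mass formula.

(4) By the Jacquet--Langlands correspondence and the Ramanujan bound for forms of weight two, the orthogonal complement of the constants in $L^2(\Gamma_i\backslash S)$ is tempered (see \cite{Lub}). So for $W_m$-invariant unit vectors in it, the matrix coefficient of $a^N$ is at most $[W_0:W_m](2N+1)p^{-N}$ in absolute value (\cite{CHH}). By (3), each $W_m$-orbit has probability measure $\gg q^{-1}p^{-3m}$. Hence for $N\ge C(m)\log q$ the translate of any such orbit by $a^N$ meets every other one.
\end{proof}

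\subsection{Separated points}

We put $\kappa=e+6$ and $L_0=C_0\log q$, where $C_0$ is a sufficiently large constant. The letters $L$ and $L'$ denote integers which are at least $L_0$. Let
\[
\mathcal B_{ij}(L)=\{b\in R[1/p]:\ \nrd b\le p^L,\ |\tr b_{ij}(1)|=1\}.
\]
We call $g\in S$ \emph{$L$-separated} if $\|b_{ij}(g)^0\|>p^{-\kappa L}$ for all $i\ne j$ and all $b\in\mathcal B_{ij}(L)$. Roughly speaking, no quaternion of small norm nearly carries $\tau_jg$ to a multiple of $\tau_ig$.

\begin{lem}\label{root}
The identity element is $L$-separated for every $L\geq L_0$.
\end{lem}

\begin{proof}
Suppose that $b\in\mathcal B_{ij}(L)$ violates the condition, and put $\tau=\tau_i/\tau_j$. Then $b=c\tau+O(p^{-\kappa L})$ with $c\in\Q_p$ and $|c|\asymp1$. The element $\omega b-b\omega$ has reduced norm $O(p^L)$ and $p$-adic size $O(p^{-\kappa L})$. It vanishes by Lemma \ref{facts}(1), so $b\in K$.

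Put $\rho=\tau/\bar\tau$. By \eqref{tau}, $\rho^e=\sigma/\bar\sigma$ for a fixed non-zero $\sigma\in\OO$. The element $b^e\bar\sigma-\bar b^e\sigma$ has reduced norm $O(p^{eL})$ and $p$-adic size $O(p^{-\kappa L})$, so it vanishes too. Thus $b/\bar b$ lies in the fixed finite set $\{x\in K:x^e=\rho^e\}$. Since $b/\bar b=\rho+O(p^{-\kappa L})$ and $L$ is large, $\rho$ belongs to this set. By Hilbert's Theorem 90 we get $\tau\in K^\times\Q_p^\times$, contrary to \eqref{tau}.
\end{proof}

\begin{lem}\label{avoid}
Let $g$ be $L$-separated, and let $L'\le L$ and $k\ge\kappa L$. Then $gu(t)a^k$ is $L'$-separated for all $t\in\Z_p$ outside a set of measure at most $p^{-L'}$.
\end{lem}

\begin{proof}
Fix $i\ne j$. For $b\in\mathcal B_{ij}(L')$ put
\[
\phi_b(t)=\|b_{ij}(gu(t)a^k)^0\|,\qquad V_b=\{t\in\Z_p:\phi_b(t)\le p^{-2L'}\}.
\]
The entries of the matrix are polynomials in $t$ of degree at most $2$. Looking at the upper right entry, we find
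\[
\sup_t\phi_b(t)\gg p^{2k}\|b_{ij}(g)^0\|>p^{2k-\kappa L}.
\]
Hence $V_b\ne\Z_p$.

Suppose that $t\in V_b\cap V_{b'}$. At the point $gu(t)a^k$, both $b_{ij}$ and $b'_{ij}$ are within $O(p^{-2L'})$ of bounded scalars. So $x=\bar bb'-\bar{b'}b$ satisfies $\|x_{jj}\|\ll p^{-2L'}$ there, while $\nrd x\le4p^{2L'}$. By Lemma \ref{facts}(1) we have $x=0$, that is, $b'\in\Q b$. The condition on the traces then gives $\phi_b=\phi_{b'}$. Thus the maximal discs of the sets $V_b$, for distinct functions $\phi_b$, are pairwise disjoint.

Let $D$ be a maximal disc in $V_b$, and let $D'$ be the next larger disc. Then $\sup_{D'}\phi_b>p^{-2L'}$. By Lagrange interpolation, a polynomial of degree at most $2$ is bounded by $\epsilon$ times its supremum on at most a proportion $O(\epsilon^{1/2})$ of a disc. So $\phi_b\le p^{-\kappa L'}$ on at most a proportion $O(p^{-(\kappa-2)L'/2})$ of $D$. Summing over the discs and the pairs $(i,j)$ gives total measure $O(p^{-2L'})$, which is less than $p^{-L'}$.
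\end{proof}

Fix $m\ge2$ and a subset $I\subset\mathcal I$ with $|I|\ge2$. For $l\ge m$ we write $g\sim_lg'$ if
\begin{equation}\label{equiv}
g'=\gamma_igw_i\quad(\gamma_i\in\Gamma_i,\ w_i\in W_m)
\end{equation}
for every $i\in I$, with all the $w_i$ congruent to each other modulo $p^l$. By Lemma \ref{facts}(3), the $w_i$ are uniquely determined by $g$ and $g'$, and this equivalence relation has $O((qp^{3l})^e)$ classes.

\begin{lem}\label{closing}
Let $g$ be $L$-separated. Let $k',k,l$ be integers with $l\geq m$ and
\[
L_0\le k'\le L/70,\qquad k\ge\kappa L+k',\qquad l\ge70(\kappa+1)k'.
\]
Then for every class $\mathcal C$ of $\sim_l$, the set of $t\in\Z_p$ with $gu(t)a^k\in\mathcal C$ has measure at most $2p^{-k'}$.
\end{lem}

\begin{proof}
Put $L'=70k'$. If $t=t_1+p^{2(k-k')}t_2$, then $u(t)a^k=u(t_1)a^{k-k'}u(t_2)a^{k'}$. By Lemma \ref{avoid} it is enough to prove the following: if $g$ is $L'$-separated, then $gu(t)a^{k'}\in\mathcal C$ on a set of measure at most $p^{-k'}$.

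Suppose not. Then there are more than $p^{k'}$ elements $g_\mu=u(t_\mu)a^{k'}$ with $gg_\mu\in\mathcal C$ and with the $t_\mu$ distinct modulo $p^{2k'}$. Fix distinct $i,j\in I$. Applying \eqref{equiv} to $gg_0$ and $gg_\mu$, we get $\gamma_\mu,\tilde\gamma_\mu\in\Gamma$ with
\[
(\gamma_\mu)_{ii}(g)=g_\mu w_{i,\mu}^{-1}g_0^{-1},\qquad(\tilde\gamma_\mu)_{jj}(g)=g_\mu w_{j,\mu}^{-1}g_0^{-1}.
\]
These two matrices have norm at most $p^{2k'}$, and their difference has norm at most $p^{2k'-l}$. The $\gamma_\mu$ are distinct, because the cosets $g_\mu W_0$ are distinct.

If the $\gamma_\mu$ all commuted, they would lie in one imaginary quadratic field. They would be units outside $p$ of norm one, with $p$-adic absolute values between $p^{-2k'}$ and $p^{2k'}$. There are at most $6(4k'+1)<p^{k'}$ such elements. So two of them, say $\gamma_1$ and $\gamma_2$, do not commute.

Then $(y_1,\dots,y_4)=(1,\gamma_1,\gamma_2,\gamma_1\gamma_2)$ is a basis of $B$. Define $\tilde y_1,\dots,\tilde y_4$ in the same way from $\tilde\gamma_1,\tilde\gamma_2$. Put $X_\mu=(y_\mu)_{ii}(g)$ and $\tilde X_\mu=(\tilde y_\mu)_{jj}(g)$. We have
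\[
\|X_\mu\|\le p^{4k'},\qquad\|X_\mu-\tilde X_\mu\|\le p^{4k'-l}.
\]
The Gram matrix $(\tr X_\mu X_{\mu'})$ has entries in $\Z[1/p]\cap[-2,2]$, of $p$-adic size at most $p^{8k'}$. Let $E\neq0$ be its determinant and $E_{\mu\mu'}$ its cofactors. They are bounded as real numbers, and
\[
1\ll|E|\le p^{32k'},\qquad|E_{\mu\mu'}|\le p^{24k'}.
\]
For every $Y\in M_2(\Q_p)$ we have
\[
\sum_{\mu,\mu'}E_{\mu\mu'}X_\mu YX_{\mu'}=E\tr Y .
\]
Indeed, after division by $E$ the left side is independent of the basis, and the identity is clear for the matrix units.

Take $y$ as in Lemma \ref{facts}(2), and put $b'=\sum E_{\mu\mu'}\,y_\mu y\,\tilde y_{\mu'}\in R[1/p]$. Then $\nrd b'\ll q^2$, and
\[
b'_{ij}(g)=E\tr y_{ij}(g)+O(p^{32k'-l}).
\]
Let $b$ be $b'$ multiplied by the rational number $|2E|$, which is a power of $p$. Then
\[
|\tr b_{ij}(g)|=1,\qquad\nrd b\ll q^2p^{64k'},\qquad\|b_{ij}(g)^0\|\ll p^{32k'-l}.
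\]
So $b\in\mathcal B_{ij}(L')$ and $\|b_{ij}(g)^0\|\le p^{-\kappa L'}$. This is impossible, since $g$ is $L'$-separated.
\end{proof}

\subsection{Shortening a relation}

A \emph{relation of level $m$ and depth $N$ at $g$} consists of a non-empty set $I\subset\mathcal I$ and non-constant functions $\Psi_i:\Gamma_i\backslash S/W_m\to\F_\ell$ $(i\in I)$ such that
\[
\sum_{i\in I}\Psi_i(gu(t)a^N)=0\qquad\text{for all }t\in\Z_p .
\]
The same functions then give a relation of depth $N-k$ at $gu(t)a^k$, for $t\in\Z_p$ and $0\le k\le N$.

The group $W_m$ acts on $\Z_p$ by $w\cdot t=(w_{11}t+w_{12})/(w_{21}t+w_{22})$. We have $wu(t)=u(w\cdot t)w'$, where $w'\in W_m$ is lower triangular. Since $a^{-N}w'a^N\in W_m$, it follows that
\begin{equation}\label{mobius}
\Psi_i(gwu(t)a^N)=\Psi_i(gu(w\cdot t)a^N).
\end{equation}
We put $l(N)=2N-m-2$.

\begin{lem}\label{drift}
Suppose that the same functions $(\Psi_i)_{i\in I}$ give a relation of level $m\geq2$ and depth $N$ at both $g$ and $g'$, where $l(N)-4\ge m$. Suppose that $g\sim_{l(N)-4}g'$ but $g\not\sim_{l(N)}g'$. Then there are a non-empty proper subset $I'\subset I$ and non-constant functions $\Psi'_i$ on $\Gamma_i\backslash S/W_{3m+12}$ such that
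\[
\sum_{i\in I'}\Psi'_i(gu(t)a^N)=0
\]
for all $t$ in some disc of radius $p^{-2m-6}$ in $\Z_p$.
\end{lem}

\begin{proof}
Take the $w_i$ of \eqref{equiv}, fix $i_0\in I$, and put $v_i=w_iw_{i_0}^{-1}$. Apply \eqref{mobius} to the relation at $g'$, and replace $t$ by $w_{i_0}^{-1}\cdot t$. This gives
\begin{equation}\label{shifted}
\sum_{i\in I}\Psi_i\bigl(gu(t)a^Nu(\xi_i(t))\bigr)=0,\qquad\xi_i(t)=p^{-2N}(v_i\cdot t-t).
\end{equation}
For $v\in W_m$ we have
\[
v\cdot t-t=\frac{v_{12}+(v_{11}-v_{22})t-v_{21}t^2}{v_{21}t+v_{22}}.
\]
This function and its Lipschitz constant are bounded by $\|v-1\|$. Using $\det v=1$ and evaluating at $t=0,\pm1$, we see that its supremum is at least $|4|\,\|v-1\|\geq p^{-2}\|v-1\|$.

By hypothesis $\|v_i-1\|\le p^{m+6-2N}$ for all $i$, and $\|v_j-1\|>p^{m+2-2N}$ for some $j$. Hence $|\xi_i(t)|\le p^{m+6}$ for all $i$ and $t$, and $|\xi_j(t_0)|>p^m$ for some $t_0$. On the disc $t_0+p^{2m+6}\Z_p$ every $\xi_i$ is constant modulo $p^m$. We put
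\[
\Psi'_i(x)=\Psi_i(xu(\xi_i(t_0)))-\Psi_i(x).
\]
This is a function on $\Gamma_i\backslash S/W_{3m+12}$. Subtracting the relation at $g$ from \eqref{shifted}, we find that $\sum_{i\in I}\Psi'_i(gu(t)a^N)=0$ on this disc.

If $\Psi'_i$ is a constant $c$, then $p^{2m+6}c=0$, because $u(p^{2m+6}\xi_i(t_0))\in W_m$. So $c=0$. Let $I'$ be the set of $i$ with $\Psi'_i\ne0$. Clearly $i_0\notin I'$.

It remains to see that $j\in I'$. The group generated by $W_m$ and $u(\xi_j(t_0))$ contains $u(p^{-m-1}\Z_p)$ and the transpose of $u(p^m\Z_p)$. So it contains $\left(\begin{smallmatrix}0&x\\-1/x&0\end{smallmatrix}\right)$ for $x=p^{-m}$ and $x=p^{-m-1}$, and hence it contains $-a$. Conjugating by powers of $a$ gives all upper and lower unipotent matrices, so the group is $S$. As $\Psi_j$ is not constant, $\Psi'_j\neq0$.
\end{proof}

\begin{prop}\label{induct}
For all $J\ge1$ and $m\ge2$ there is a constant $C(J,m)\geq C_0$ with the following property. If $L\ge C(J,m)\log q$ and $g$ is $L$-separated, then there is no relation at $g$ with $|I|\le J$, of level $m$ and of depth $N\ge3\kappa L$.
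\end{prop}

\begin{proof}
We use induction on $J$, for all $m$ at once. If $I=\{i\}$, then \eqref{mobius} shows that $\Psi_i$ vanishes on $\Gamma_igW_ma^NW_m$. This set is $S$ by Lemma \ref{facts}(4), which is a contradiction.

Now suppose that there is a relation with $|I|=J\ge2$. Let $L'$ be the least integer which exceeds both $2m+6$ and $C(J-1,3m+12)\log q$. We put
\[
N_0=4\kappa L',\qquad k'=7eN_0,\qquad N_1=40(\kappa+1)k',\qquad N_2=N_1-N_0 .
\]
These numbers are $O(\log q)$, with constants depending also on $J$ and $m$. We choose $C(J,m)$ so large that $L\ge N_1+k'$.

For $N_0\le M\le N_1$ put $g_M(t)=gu(t)a^{N-M}$. The relation holds at $g_M(t)$ with depth $M$. Let $\Omega$ be the set of $t\in\Z_p$ for which all the $g_M(t)$ are $L'$-separated. By Lemma \ref{avoid}, its measure is at least $1-(N_1+1)p^{-L'}\ge1/2$. We shall show that its measure is also less than $1/2$.

We first claim that for $t,t'\in\Omega$ and $N_0\le M\le N_1$,
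\begin{equation}\label{gap}
g_M(t)\sim_{l(M)-4}g_M(t')\quad\Longrightarrow\quad g_M(t)\sim_{l(M)}g_M(t').
\end{equation}
Otherwise Lemma \ref{drift} applies at $g_M(t)$. The disc which it provides has measure greater than $p^{-L'}$. By Lemma \ref{avoid} it contains a point $t_1$ such that $g_M(t)u(t_1)a^{\kappa L'}$ is $L'$-separated. At this point the functions $\Psi'_i$ give a relation with fewer than $J$ terms, of level $3m+12$ and depth $M-\kappa L'\ge3\kappa L'$. This contradicts the induction hypothesis, and \eqref{gap} is proved.

Next we divide $\Omega$ into cells. Fix $i_0\in I$. Let $W'$ be the subgroup of $W_m$ defined by $w_{21}\equiv0\pmod{p^{m+2N_2}}$, which has index $p^{2N_2}$. We put $t$ and $t'$ in the same cell if $g_{N_0}(t)\sim_{l(N_0)}g_{N_0}(t')$ and the element $w_{i_0}$ of \eqref{equiv} lies in $W'$. The number of cells is
\begin{equation}\label{cells}
\ll(qp^{6N_0})^ep^{2N_2}.
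\end{equation}

Let $t$ and $t'$ lie in the same cell. Since $g_{M+1}=g_Ma^{-1}$, passing from $M$ to $M+1$ replaces each $w_i$ by $aw_ia^{-1}$. This multiplies the upper right entry by $p^2$ and the lower left entry by $p^{-2}$. By the definition of $W'$, the conjugate of $w_{i_0}$ remains in $W_m$ up to $M=N_1$. A congruence modulo $p^{l(M)}$ among the $w_i$ becomes a congruence modulo $p^{l(M)-2}=p^{l(M+1)-4}$. In particular all the conjugates lie in $W_m$. Then \eqref{gap} improves the congruence to one modulo $p^{l(M+1)}$.

By induction on $M$, the points $g_{N_1}(t)$ belonging to one cell lie in a single class $\mathcal C$ of $\sim_{l(N_1)}$. Moreover, for any two of them the upper right entry of $w_{i_0}$ is divisible by $p^{m+2N_2}$.

Now let $t$ lie in the cell, and let $t'=t+p^{2(N-N_1)}y$ with $y\in p^m\Z_p$. Then $g_{N_1}(t')=g_{N_1}(t)u(y)\in\mathcal C$. If $t'$ also lies in the cell, then $w_{i_0}=u(y)$ by uniqueness, so $y\in p^{m+2N_2}\Z_p$. Therefore the cell occupies at most a proportion $p^{-2N_2}$ of the set $\{t:g_{N_1}(t)\in\mathcal C\}$.

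We have $70k'\le L$, $N-N_1\ge\kappa L+k'$ and $l(N_1)\ge70(\kappa+1)k'$. So Lemma \ref{closing} applies, and each cell has measure at most $2p^{-2N_2-k'}$. By \eqref{cells}, the measure of $\Omega$ is
\[
\ll(qp^{6N_0})^ep^{-7eN_0}=(qp^{-N_0})^e .
\]
Since $N_0\ge L_0$, this is less than $1/2$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose that some $\Psi_i$ is not constant. Add all the constant functions to it and discard their indices. We obtain a relation of level $2s$ and depth $N$ at the identity, with at most $e$ terms. Put $L=\lceil C(e,2s)\log q\rceil$. The identity is $L$-separated by Lemma \ref{root}. So Proposition \ref{induct} gives $N<3\kappa L\ll\log q$.
\end{proof}

\end{document}
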